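\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\VC}{\mathcal{VC}yc}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cone}{cone}

\title[Isotropy groups of actions on disks]{On isotropy groups of actions on disks: the Farrell--Hsiang method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every virtually poly-$\ZZ$-group admits a finitely $\VC$-amenable action on a closed disk, and that right-angled Artin groups and cocompact arithmetic groups act on disks with virtually cyclic isotropy. In particular, $\ZZ^2$ acts on a disk without finite orbits, which answers a question of Bartels.
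\end{abstract}

\maketitle

\section{Introduction}

If a group acts on a closed disk, then each of its cyclic subgroups has a fixed point by Brouwer's theorem. It is a classical problem to decide which other subgroups are forced to have fixed points. For smooth actions of finite groups, this was settled by Oliver \cite{Oli}.

For infinite groups, the problem is tied to the Farrell--Jones Conjecture. A \emph{Euclidean retract} is a compact retract of some $\RR^n$. A group satisfies the conjecture if it admits a \emph{finitely $\VC$-amenable} action on a Euclidean retract \cite{BLR2,BL}. This condition, recalled in Section~\ref{sec_amenable}, asks for almost equivariant maps to simplicial complexes of bounded dimension with virtually cyclic isotropy. Hyperbolic groups have such actions on their compactified Rips complexes \cite{BM,BLR1}.

In his ICM address \cite[Section 2]{Bar2}, Bartels asks which groups admit finitely $\VC$-amenable actions on Euclidean retracts, and which groups admit actions on Euclidean retracts with virtually cyclic isotropy. He lists hyperbolic groups as the only examples known to him, and points out that the second question is open even for $\ZZ^2$, both for Euclidean retracts and for disks. We know of no subsequent progress. Our main result is the following.

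\begin{theorem}\label{thm_polyz}
Every virtually poly-$\ZZ$-group admits a finitely $\VC$-amenable action on a closed disk. All isotropy groups of this action are virtually cyclic.
\end{theorem}

\begin{corollary}\label{cor_periodic}
For every sufficiently large $n$, both the disk $D^n$ and the sphere $S^n$ admit two commuting homeomorphisms without a common periodic point.
\end{corollary}

We can answer the second question for many more groups.

\begin{theorem}\label{thm_linear}
Suppose that a finite index subgroup of $G$ is isomorphic to a subgroup of $GL_d(\ZZ)$ whose unipotent elements form a subgroup. Then $G$ acts on a closed disk with virtually cyclic isotropy.

This applies to groups which virtually embed into a finitely generated right-angled Artin group, and to arithmetic subgroups of $\QQ$-anisotropic semisimple groups.
\end{theorem}

For $GL_d(\ZZ)$ itself we obtain less, namely an action on a disk whose isotropy groups are virtually cyclic or virtually unipotent. All actions in this article are by homeomorphisms. We make no claims about smoothness, and we do not optimize dimensions.

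Our starting point is the form of the Farrell--Hsiang method developed by Ullmann and Winges \cite{UW}. A finite group $D$ is a \emph{Dress group} if it has a normal series $P\unlhd C\unlhd D$ in which $P$ and $D/C$ have prime power order and $C/P$ is cyclic. By Oliver's work, every finite group acts on a finite contractible complex whose stabilizers are Dress groups. Ullmann and Winges invert the equivariant maps which are non-equivariant homotopy equivalences, and deduce that the unit of the resulting Swan group is induced from Dress subgroups. They apply this to a sequence of finite quotients of an infinite group.

The earlier result closest to ours is due to Winges \cite{Win}, who used the same complexes to show that certain Farrell--Hsiang groups are transfer reducible. There the space changes with the required degree of almost equivariance, and each single action has only finite orbits. The product of all these spaces has small isotropy, but infinite dimension. Our task is to use infinitely many induction relations in one space of finite dimension. We arrange them along a rooted tree. The pieces which connect consecutive levels are built from an auxiliary action of the following kind.

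\begin{definition}\label{def_deformable}
An action of $G$ on a compact Euclidean neighborhood retract $M$ is \emph{deformable} if it is the end point $\alpha_1$ of a continuous path $(\alpha_t)_{t\in[0,1]}$ of actions on $M$ such that $\alpha_0$ leaves a Euclidean retract in $M$ invariant.
\end{definition}

A free action of $\ZZ^2$ on the circle by rotations is an example. By the \emph{rank} of a finite group we mean the least $r$ such that each subgroup of prime power order is generated by $r$ elements. We write $M^{*m}$ for the $m$-fold join of $M$.

\begin{theorem}\label{thm_main}
Let $G$ be a countable group with a deformable action on $M$. Let $\pi_k\colon G\to\Phi_k$, $k\geq0$, be homomorphisms to finite groups of bounded rank. Then there are an action of $G$ on a Euclidean retract $X$, a number $m$, and finite $\Phi_k$-sets $I_k$ whose stabilizers are Dress groups, such that for every $k\geq1$ there is a $G$-map
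\[
X\to M^{*m}*(I_0\times\dots\times I_{k-1}).
\]
In particular, if $H\leq G$ fixes a point of $X$, then $H$ fixes a point of $M$ or all $\pi_k(H)$ are Dress groups.
\end{theorem}

\subsection{Structure of the article}
In Section~\ref{sec_resolutions}, we show that certain wedges of spheres can be replaced by spaces whose isotropy is no larger than that of $M$. Section~\ref{sec_induction} adds a dimension bound to the induction theorem of \cite{UW}. We combine these results in Section~\ref{sec_retract} to prove Theorem~\ref{thm_main}, and we pass from retracts to disks in Section~\ref{sec_disks}.

The remaining sections supply the input. Section~\ref{sec_linear} provides deformable actions and finite quotients for subgroups of $GL_d(\ZZ)$. Section~\ref{sec_amenable} treats contracting maps. The results stated above are deduced in Section~\ref{sec_applications}.

\section{Resolutions}\label{sec_resolutions}

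By an \emph{ENR} we mean a compact Euclidean neighborhood retract. We use the following standard facts, see \cite{Bor}. A compact metrizable space is an ENR if and only if it is finite-dimensional and every neighborhood $U$ of a point contains a neighborhood which is contractible in $U$. The Euclidean retracts are the contractible ENRs, and they are absolute extensors. Inclusions of ENRs are cofibrations. Products, adjunction spaces and double mapping cylinders of ENRs are ENRs.

A \emph{$G$-ENR} is an ENR with an arbitrary $G$-action. As in \cite[Section 8]{UW}, an \emph{equivalence} is a $G$-map which is a homotopy equivalence after forgetting the action. Spheres carry the trivial action. Fix a deformable action of $G$ on $M$.

\begin{definition}
A $G$-ENR $B$ has \emph{size at most $m$} if $\dim B\leq m$ and there is a $G$-map $B\to M^{*m}$. A \emph{resolution} of a $G$-ENR $K$ is an equivalence $B\to K$ from a $G$-ENR of finite size. We call $K$ \emph{$m$-resolvable} if $\dim K\leq m$ and $K$ has a resolution of size at most $m$.
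\end{definition}

If $K\to K'$ is an equivalence, then a resolution of $K$ yields one of $K'$. Note also that the double mapping cylinder of $B_1\leftarrow B_0\to B_2$ maps equivariantly to $B_1*B_2$.

\begin{lemma}\label{lem_factor}
Let $K$ be $m$-resolvable, let $A$ have size at most $m$, and let $f\colon A\to K$ be a $G$-map. Then $f$ factors equivariantly through a resolution of $K$ of size at most $2m+1$.
\end{lemma}
\begin{proof}
Choose a resolution $q\colon B\to K$ of size at most $m$. Let $B'$ be the double mapping cylinder of
\[
A\times K\xleftarrow{\mathrm{id}\times q}A\times B\xrightarrow{\mathrm{pr}}B.
\]
It has dimension at most $2m+1$ and maps to $A*B$. The left arrow is an equivalence, so the inclusion $B\to B'$ is one as well. Hence the map $B'\to K$ given by $q$ and the projection $A\times K\to K$ is an equivalence. The graph $A\to A\times K\subset B'$ of $f$ is the required lift.
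\end{proof}

\begin{lemma}\label{lem_pushout}
The double mapping cylinder of a diagram $K_1\leftarrow K_0\to K_2$ of $m$-resolvable $G$-ENRs is $(4m+2)$-resolvable.
\end{lemma}
\begin{proof}
Choose a resolution $B_0\to K_0$ of size at most $m$. By Lemma~\ref{lem_factor}, the maps $B_0\to K_i$ factor through resolutions $B_i\to K_i$ of size at most $2m+1$. The induced map of double mapping cylinders is an equivalence by the gluing lemma.
\end{proof}

The next lemma is the only place where deformability is used. Its proof is a form of Mather's trick \cite{Mat}.

\begin{lemma}\label{lem_circle}
The circle has a resolution $\sS\to S^1$.
\end{lemma}
\begin{proof}
Let $G$ act on $M\times[0,1]$ by $\alpha_t$ on $M\times\{t\}$. Collapse the invariant Euclidean retract in $M\times\{0\}$. The result is a $G$-ENR $K$ with a fixed point, and $M\times\{1\}\to K$ is a resolution. Let $c\colon K\to K$ be the constant map onto the fixed point. By Lemma~\ref{lem_pushout}, the double mapping cylinder of
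\[
K\xleftarrow{(\mathrm{id},\mathrm{id})}K\sqcup K\xrightarrow{(\mathrm{id},c)}K
\]
has a resolution. This space is the mapping torus of $c$, that is, a cone whose apex is identified with a point of its base. Therefore its projection to $S^1$ is an equivalence.
\end{proof}

For a finite $G$-set $J$, put $JS^j:=J_+\wedge S^j$. The following moves are a homotopy-theoretic version of attaching round handles \cite{Asi}.

\begin{lemma}\label{lem_moves}
Let $K$ be a pointed $G$-ENR, $J$ a finite $G$-set and $j\geq1$. Each of the following moves turns an $m$-resolvable space into an $m'$-resolvable space, where $m'$ depends only on $m$, $j$ and $M$:
\begin{enumerate}
\item replacing $K$ by $K\vee JS^j\vee JS^{j+1}$;
\item replacing $K\vee JS^j\vee JS^{j+1}$ by $K$;
\item replacing $K$ by $C(f)\vee JS^{j+2}$, where $C(f)$ is the reduced mapping cone of a pointed $G$-map $f\colon JS^j\to K$.
\end{enumerate}
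\end{lemma}
\begin{proof}
Let $L=JS^i$ with $0\leq i\leq j$, and let $CL$ be its reduced cone. Consider a pointed $G$-map $h\colon L\wedge S^1_+\to K'$ to an $m$-resolvable space. Then $C(h)$ is the pushout of
\[
CL\times S^1\leftarrow L\times S^1\to K',
\]
and so it receives an equivalence from the double mapping cylinder. The first two spaces are resolved by $CL\times\sS$ and $L\times\sS$. By Lemma~\ref{lem_pushout}, $C(h)$ is resolvable with a bound of the required kind.

For $i\geq1$ there is a pointed $G$-homotopy equivalence $JS^i\wedge S^1_+\simeq JS^i\vee JS^{i+1}$. For (1), take $i=j-1$ and $h$ constant. For (2), take $i=j$ and let $h$ correspond to the inclusion of $JS^j\vee JS^{j+1}$. For (3), take $i=j$ and let $h$ correspond to $f$ on $JS^j$ and the constant map on $JS^{j+1}$.
\end{proof}

Let $A(G)$ be the Grothendieck group of finite $G$-sets. A \emph{bouquet} is a finite wedge $K=\bigvee_{j\geq1}J_jS^j$. Its \emph{class} is $[K]=\sum_j(-1)^j[J_j]\in A(G)$. A \emph{based $G$-complex} is a finite complex $Z$ whose $1$-skeleton is a point and whose $j$-skeleton, for $j\geq2$, is the mapping cone of a pointed $G$-map from some $J_jS^{j-1}$ to the $(j-1)$-skeleton. Its class $[Z]$ is defined by the same formula.

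The next statement is modeled on Thomason's classification of dense subcategories by subgroups of $K_0$ \cite{Tho}.

\begin{proposition}\label{prop_bouquet}
Let $Z$ be a based $G$-complex which is non-equivariantly contractible. Let $K$ be a bouquet with $[K]=-1+[Z]$ or $[K]=-1-[Z]$. Then $K$ is $m$-resolvable, where $m$ depends only on $M$, $\dim K$ and $\dim Z$.
\end{proposition}
\begin{proof}
Replacing $Z$ by its suspension if necessary, assume $[K]=-1-[Z]$. Start with $S^1$ and use move (3) to attach the skeleta of $Z$, one at a time. This shows that $S^1\vee Z\vee K'$ is resolvable, where $K'=\bigvee_jJ_jS^{j+1}$. Collapsing $Z$ is an equivalence. Hence the bouquet $S^1\vee K'$ is resolvable, and its class is $[K]$.

It remains to connect two bouquets of the same class by moves (1) and (2). For $j\geq1$, a summand $JS^{j+2}$ can be traded for $JS^j$: add $JS^j\vee JS^{j+1}$, then remove $JS^{j+1}\vee JS^{j+2}$. So we may assume that the bouquets are $J_1S^1\vee J_2S^2$ and $J_1'S^1\vee J_2'S^2$. Equality of classes means $J_2\sqcup J_1'\cong J_2'\sqcup J_1$. They become isomorphic after adding $J_1'S^1\vee J_1'S^2$ to the first and $J_1S^1\vee J_1S^2$ to the second. The total number of moves is bounded in terms of $\dim K$ and $\dim Z$.
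\end{proof}

\section{Induction in bounded dimension}\label{sec_induction}

Subgroups and quotients of Dress groups are Dress groups. A Dress group has non-cyclic Sylow subgroups for at most two primes. We use Oliver's theorem in the following form.

\begin{theorem}[{\cite{Oli}, \cite[Corollary 2.10]{Win}}]\label{thm_oliver}
For every finite group $\Phi$ there is a finite contractible $\Phi$-CW-complex whose stabilizers are Dress groups.
\end{theorem}

Winges bounds the dimension of this complex in terms of the length of chains of subgroups, which is unbounded for our quotients. The following weaker conclusion only needs a bound on the rank. The proof follows Oliver's construction.

\begin{proposition}\label{prop_induction}
Let $\Phi$ be a finite group of rank at most $r$. There are a contractible based $\Phi$-complex $Z$ of dimension at most $2r+9$ and finite $\Phi$-sets $I^+$, $I^-$ whose stabilizers are Dress groups such that
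\[
1-[Z]=[I^+]-[I^-]\in A(\Phi).
\]
\end{proposition}
\begin{proof}
Let $D$ be a complex as in Theorem~\ref{thm_oliver}. Choose a bouquet $Z_0$ of $2$- and $3$-spheres whose class is $1$ minus the equivariant Euler characteristic of $D$. Then $\tilde\chi(Z_0^H)=1-\chi(D^H)$ for all $H\leq\Phi$. This number is $1$ if $H$ is not a Dress group. It is $0$ if $H$ is cyclic modulo a normal $p$-subgroup, by Smith theory and the Lefschetz formula.

We enlarge $Z_0$ by attaching orbits of cells along pointed cellular maps, and write $Z$ for the current complex. All new cells have stabilizers of prime power order, so the fixed sets of other subgroups never change. All fixed sets are simply connected.

We treat the conjugacy classes of non-trivial subgroups of prime power order in order of decreasing cardinality. Let $P$ be such a $p$-group, and let $\cP$ be the poset of $p$-subgroups which properly contain $P$. Assume that $Z^Q$ is $\FF_p$-acyclic for all $Q\in\cP$. We will make $Z^P$ acyclic over $\FF_p$ using cells of type $\Phi/P$ and of dimension at most $n+1$, where $n:=r+3$.

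We claim that $H_i(Z^P;\FF_p)=0$ for $i>n$. The total complex of the double complex
\[
\bigoplus_{Q_0<\dots<Q_a\text{ in }\cP}\tilde C_b(Z^{Q_a};\FF_p)
\]
is acyclic. Hence the mapping cone of its augmentation to $\tilde C_*(Z^P;\FF_p)$ computes $\tilde H_*(Z^P;\FF_p)$. Filter this cone by $b$. A cell $c$ of $Z^P$ other than the base point contributes the reduced homology of $\cP_c=\{Q\in\cP\mid Q\leq\Phi_c\}$, shifted up by $\dim c+1$. If $c$ is not a cell of $Z_0$, then $\Phi_c$ is the largest element of $\cP_c$, so there is no contribution. Otherwise $\dim c\leq3$. In this case, $Q\mapsto N_Q(P)/P$ is a homotopy equivalence from $\cP_c$ to the poset of non-trivial $p$-subgroups of $N_{\Phi_c}(P)/P$. By \cite[Proposition 2.1]{Quillen}, the latter is homotopy equivalent to its subposet of elementary abelian groups, which has dimension less than $r$. This proves the claim.

Attach cells of type $\Phi/P$ and of dimension at most $n$ to make $Z^P$ $(n-1)$-connected. Its reduced $\FF_p$-homology is now a single module $L=\pi_n(Z^P)\otimes\FF_p$ over $W=N_\Phi(P)/P$.

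Let $W_p$ be a Sylow $p$-subgroup of $W$. The singular set of the action of $W_p$ on $Z^P$ is a union of $\FF_p$-acyclic complexes $Z^Q$ whose intersections are of the same form. Dividing it out, we see that $L$ is the only homology group of a finite complex of free $\FF_p[W_p]$-modules. Such modules are also injective, so $L$ is projective over $\FF_p[W_p]$, and hence over $\FF_p[W]$. The Brauer character of $L$ at a $p$-regular element $w\neq1$ is $\pm\tilde\chi(Z^H)$, where $H$ is the preimage of $\langle w\rangle$. This equals $\pm\tilde\chi(Z_0^H)=0$. The Brauer characters of the indecomposable projectives are linearly independent, and the projective cover of $\FF_p$ occurs once in $\FF_p[W]$. Thus $L$ is free. Attaching $(n+1)$-cells along lifts of a basis makes $Z^P$ acyclic over $\FF_p$.

After all $P$ have been treated, $Z$ has dimension at most $e:=r+4$. Attach free cells of dimension at most $e$ to make it $(e-1)$-connected. Then $L:=H_e(Z;\ZZ)$ is free over $\ZZ$. By the argument just given, $L/pL$ is projective over each Sylow $p$-subgroup of $\Phi$. So $L$ is projective over $\ZZ[\Phi]$ \cite{Rim}.

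By Swan's theorem \cite{Swa}, a finitely generated projective $\ZZ[\Phi]$-module embeds into a free module with finite index prime to any given positive integer. Choose two embeddings $L\to F$ with coprime indices. The tensor product of these two-term complexes is an exact sequence
\[
0\to L\otimes L\to(L\otimes F)\oplus(F\otimes L)\to F\otimes F\to0.
\]
Its last two terms are free, so $H_{2e}(Z\wedge Z)=L\otimes L$ is stably free. Add free orbits of $2e$-spheres to $Z\wedge Z$ to make this module free, and kill it with free $(2e+1)$-cells. Call the result $Z$ from now on. It is contractible and has dimension at most $2r+9$.

If $H$ is not a Dress group, then $\tilde\chi(Z^H)=\tilde\chi(Z_0^H)^2=1$. Write $1-[Z]=\sum_{(H)}n_H[\Phi/H]$. If $H$ is maximal with $n_H\neq0$, then $1-\tilde\chi(Z^H)\neq0$, so $H$ is a Dress group. Hence only Dress groups occur in this sum.
\end{proof}

\section{The Euclidean retract}\label{sec_retract}

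This section contains the proof of Theorem~\ref{thm_main}. Apply Proposition~\ref{prop_induction} to each $\Phi_k$ to obtain $Z_k$ and $I_k=I_k^+\sqcup I_k^-$. We let $G$ act on these through $\pi_k$, and write $\sgn i=\pm$ for $i\in I_k^\pm$.

\subsection{The pieces}
Let $Y^+$ be a point and $Y^-=S^1\vee S^1$, both with the trivial action. Thus $\chi(Y^\epsilon)=\epsilon$, where we identify signs with $\pm1$. Put
\[
B^\epsilon=Y^\epsilon\times\sS,\qquad W^\epsilon=Y^\epsilon\times\cone(\sS),\qquad T^\epsilon=(Y^\epsilon\times S^1)/(Y^\epsilon\times\{1\}).
\]

\begin{lemma}\label{lem_pieces}
For every $k$ and $\epsilon$ there is a $G$-map
\[
B^\epsilon\sqcup\coprod_{i\in I_k}B^{\epsilon\sgn i}\to A_k^\epsilon
\]
to a $G$-ENR whose size is bounded independently of $k$, with the following property. Let $N_k^\epsilon$ be its mapping cylinder. Let $U_k^\epsilon$ be obtained from $N_k^\epsilon$ by attaching $W^{\epsilon\sgn i}$ along $B^{\epsilon\sgn i}$ for every $i\in I_k$. Then there is a non-equivariant homotopy equivalence $\tau\colon U_k^\epsilon\to W^\epsilon$ relative to $B^\epsilon$ which is constant on each of the attached copies of $W^\pm$.
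\end{lemma}
\begin{proof}
Consider $K=Y^\epsilon\vee\bigvee_{i\in I_k}T^{\epsilon\sgn i}$, where $G$ permutes the summands. We have $T^+=S^1$ and $T^-\simeq S^1\vee S^2\vee S^2$. So $K$ is $G$-homotopy equivalent to a bouquet of dimension at most $2$ and class
\[
(\epsilon-1)-\epsilon\big([I_k^+]-[I_k^-]\big)=-1+\epsilon[Z_k].
\]
By Proposition~\ref{prop_bouquet}, $K$ is $m$-resolvable for some $m$ independent of $k$. Map $B^\epsilon$ to $K$ by the projection to $Y^\epsilon$. Map the $i$-th copy of $B^\pm$ to the $i$-th summand by $Y^\pm\times\sS\to Y^\pm\times S^1\to T^\pm$. Lemma~\ref{lem_factor} lifts these maps to a resolution $A_k^\epsilon\to K$ of bounded size.

By the gluing lemma, we get a homotopy equivalence
\[
U_k^\epsilon\to Y^\epsilon\vee\bigvee_{i\in I_k}(Y^{\epsilon\sgn i}\times D^2)/(Y^{\epsilon\sgn i}\times\{1\}).
\]
The summands indexed by $I_k$ are contractible. Collapsing them gives a homotopy equivalence $\kappa\colon U_k^\epsilon\to Y^\epsilon$ which is the projection on $B^\epsilon$ and is constant on the attached copies of $W^\pm$. Since $\cone(\sS)$ is an absolute extensor, the projection $B^\epsilon\to\sS$ extends to a map $\omega\colon U_k^\epsilon\to\cone(\sS)$ which is also constant on these copies. Then $\tau=(\kappa,\omega)$ is a homotopy equivalence which restricts to the identity on $B^\epsilon$. Both inclusions of $B^\epsilon$ are cofibrations, so $\tau$ is a homotopy equivalence relative to $B^\epsilon$.
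\end{proof}

\subsection{The tree of pieces}
Put $V_k=I_0\times\dots\times I_{k-1}$, where $V_0$ is a point. The sign of $v\in V_k$ is the product of the signs of its entries. The \emph{children} of $v$ are the elements $(v,i)\in V_{k+1}$. Let $N_v$, $B_v$, $W_v$ and $U_v$ be copies of $N_k^\epsilon$, $B^\epsilon$, $W^\epsilon$ and $U_k^\epsilon$, where $\epsilon$ is the sign of $v$. Identify $B_{(v,i)}\subset N_{(v,i)}$ with the $i$-th copy of $B^\pm$ in $N_v$.

Let $P_k$ be the union of all $N_v$ with $v\in V_j$, $j<k$, and put $P_0=B^+$. This is a $G$-ENR, where $G$ acts diagonally on indices and pieces. Let $X_k$ be obtained from $P_k$ by collapsing each $B_v$, $v\in V_k$, to a point, which we also call $v$. Collapsing the image of each $N_v$, $v\in V_k$, defines a $G$-map $X_{k+1}\to X_k$. Set
\[
X:=\varprojlim X_k.
\]
This is a compact metrizable $G$-space. It is finite-dimensional since the dimensions of the $X_k$ are bounded. As a set, it is the disjoint union of $\bigcup_kP_k$ and $\prod_kI_k$. A point of the first set has a neighborhood which is open in some $P_k$, so $X$ is locally contractible there. For $v\in V_k$, let $X(v)$ be the preimage of $v$ under $X\to X_k$. If $\xi\in\prod_kI_k$, the sets $X(v)$ for the initial segments $v$ of $\xi$ form a neighborhood basis of $\xi$.

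\begin{proposition}\label{prop_er}
The space $X$ is a Euclidean retract.
\end{proposition}
\begin{proof}
It suffices to show that $X$ is contractible, and that $X(w)$ is contractible in $X(v)$ whenever $w$ is a child of $v$. The action plays no role here.

Put $R_k=P_k\cup\bigcup_{v\in V_k}W_v$. It maps to $X_k$ by collapsing the $W_v$, and $R_{k+1}=P_k\cup\bigcup_{v\in V_k}U_v$. Lemma~\ref{lem_pieces} provides maps
\[
\tau_k\colon R_{k+1}\to R_k,\qquad\sigma_k\colon R_k\to R_{k+1}
\]
and a homotopy $\sigma_k\tau_k\simeq\mathrm{id}$, all over $X_k$. The composites $R_k\to R_j\to X_j$, $j\geq k$, formed with the maps $\sigma$, are compatible. They define a map $s_k\colon R_k\to X$ over $X_k$ with $s_{k+1}\sigma_k=s_k$. The map $\tau_k$ factors through $X_{k+1}$. So it induces a map $p_k\colon X\to X_{k+1}\to R_k$ over $X_k$, and $\tau_kp_{k+1}=p_k$.

Let $f_k=s_kp_k\colon X\to X$. We obtain a homotopy
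\[
f_k=s_{k+1}\sigma_k\tau_kp_{k+1}\simeq s_{k+1}p_{k+1}=f_{k+1}
\]
over $X_k$, which we parametrize by $[k,k+1]$. Concatenate these homotopies, and use the identity at time $\infty$. The resulting map $X\times[0,\infty]\to X$ is continuous because its $X_j$-coordinate is stationary on $[j,\infty]$.

Thus $f_k$ is homotopic to the identity over $X_k$. This homotopy preserves $X(v)$ for $v\in V_k$, and $f_k$ is constant on $X(w)$ for every child $w$ of $v$. Finally, $f_0$ factors through $R_0=\cone(\sS)$, so $X$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
It remains to construct the maps to the joins. Let $m_0$ bound the sizes of all $A_k^\epsilon$. The space $P_k$ consists of copies of the $A_j^\epsilon$, $j<k$, of cylinders joining copies on consecutive levels, and of collars of the $B_v$ with $v\in V_0\cup V_k$. Collapse these collars. The result is a double mapping cylinder whose ends are the unions of the copies on even and on odd levels. Hence there is a $G$-map $\mu\colon P_k\to M^{*2m_0}$.

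The space $X$ is the union of $P_k$ and the disjoint sets $X(v)$, $v\in V_k$. Send $X(v)$ to $v\in M^{*2m_0}*V_k$. On the collar of $B_v$ in $P_k$, interpolate between $v$ and $\mu$, using the collar coordinate as the join coordinate. Use $\mu$ on the rest of $P_k$. This is the required $G$-map. The last assertion holds because a subgroup which fixes a point of a join fixes a point of one of the factors.
\end{proof}

\section{From retracts to disks}\label{sec_disks}

The argument in this section adapts a construction of Farrell and Lafont \cite{FL}. A compact metric space $\overline O$ is a \emph{$\mathcal Z$-compactification} of an open subset $O$ if there is a homotopy $h_t$ of $\overline O$ with $h_0=\mathrm{id}$ and $h_t(\overline O)\subset O$ for $t>0$. If $O$ is a manifold, then $\overline O$ is an absolute neighborhood retract by Hanner's domination criterion, and it is homotopy equivalent to $O$. A closed subset is \emph{$1$-LCC} if small loops in its complement near any of its points bound small disks in its complement. This holds for $\overline O\setminus O\subset\overline O$. We need three results.
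\begin{enumerate}
\item[(a)] A closed $1$-LCC subset $B$ of $\RR^n$, $n\geq6$, which is an absolute neighborhood retract of codimension at least $3$ has a manifold neighborhood $N$ which is the mapping cylinder of a proper map $\partial N\to B$ \cite[Theorem 3.1.1]{Quinn}.
\item[(b)] If $\overline O$ is a $\mathcal Z$-compactification of an open $n$-manifold $O$, $n\geq5$, then the double of $\overline O$ along $\overline O\setminus O$ is a closed $n$-manifold \cite{AG}.
\item[(c)] A closed manifold which is $1$-LCC embedded with codimension one in a manifold of dimension at least $5$ is locally flat. This is due to \v Cernavski\u\i{} and Daverman, see \cite[Chapter 7]{DV}.
\end{enumerate}

\begin{theorem}\label{thm_disk}
Suppose that $G$ acts freely and properly on a contractible manifold $E$. For every action of $G$ on a Euclidean retract $X$, there is an action of $G$ on a closed disk which admits a $G$-map to $X$.
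\end{theorem}
\begin{proof}
The space $B=X\times_GE$ is a locally compact, separable, finite-dimensional absolute neighborhood retract. Embed it as a closed subset of $\RR^{a}\subset\RR^{a+3}$ with $a\geq3$. It is $1$-LCC in $\RR^{a+3}$ by general position. Let $N$ be as in (a), and let $\hat N\to N$ be the pullback of the $G$-covering $X\times E\to B$. The cylinder projection gives a $G$-map $r\colon\hat N\to X\times E\to X$. Fix $e_0\in E$. Sliding along the cylinder and then contracting $E$ defines a homotopy $\kappa$ over $X$ from $\mathrm{id}_{\hat N}$ to $z\mapsto(r(z),e_0)$.

Put $W=\hat N\times[0,\infty[$. This is a contractible $G$-manifold with boundary. Let $W^+$ be its one-point compactification, and define
\[
\overline W=\{((z,s),r(z))\mid(z,s)\in W\}\cup(\{\infty\}\times X)\subset W^+\times X.
\]
Then $\overline W=W\sqcup X$ is a compact metrizable $G$-space with a $G$-map $r\colon\overline W\to X$. Choose a proper function $\nu_0\colon\hat N\to[0,\infty[$. Put $\nu(z,s)=\nu_0(z)+s$ on $W$ and $\nu=\infty$ on $X$. A sequence converges to $x\in X$ if and only if $\nu$ tends to $\infty$ and $r$ tends to $x$ along it.

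For $T\geq0$ and $w=(z,s)$, let $\gamma_{T,w}\colon[0,3]\to W$ be the following path. It first raises $s$ linearly to $\max(s,T)$, then applies $\kappa$ to $z$, and finally lowers the second coordinate linearly to $T$. Put $h_T(w)=\gamma_{T,w}(\theta)$, where $\theta$ is the point of $[0,3]$ closest to $\nu(w)-T$. For $x\in X$, put $h_T(x)=((x,e_0),T)$. These maps $\overline W\to W$ are jointly continuous. They commute with $r$, are the identity on $\{\nu\leq T\}$, and preserve $\{\nu\geq T\}$. Hence they extend continuously by $h_\infty=\mathrm{id}$.

We can also push $W$ into its interior $O$ along a collar, by amounts which tend to zero at infinity. Composing the two homotopies shows that $\overline W$ is a $\mathcal Z$-compactification of $O$. Let $h_t$, $t\in[0,1]$, now denote a homotopy witnessing this.

Let $\rho$ be the distance from $\overline W\setminus O$, and set
\[
\Delta=\{(w,u)\in\overline W\times\RR\mid|u|\leq\rho(w)\}.
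\]
This is $\overline W\times[-1,1]$ with the intervals over $\overline W\setminus O$ collapsed. So it is a $G$-space with a $G$-map to $X$. It is a $\mathcal Z$-compactification of $O\times\left]-1,1\right[$: apply $h_t$ to $w$, and truncate $u$ to absolute value at most $(1-t)\rho(h_tw)$. The remainder $\partial\Delta$ is the double of $\overline W$.

By (b), both $\partial\Delta$ and the double of $\Delta$ are closed manifolds. The former is $1$-LCC in the latter, so it is locally flat by (c). Thus $\Delta$ is a compact contractible manifold with boundary $\partial\Delta$. The boundary of $\Delta\times[0,1]$ is simply connected by van Kampen's theorem. So $\Delta\times[0,1]$ is a disk by the topological $h$-cobordism theorem.
\end{proof}

\section{Integral linear groups}\label{sec_linear}

Let $\Gamma(n)\leq GL_d(\ZZ)$ be the principal congruence subgroup of level $n$. We work inside $\Gamma(105)$, because $105=3\cdot5\cdot7$. If a root of unity $\zeta$ is an eigenvalue of an element of $\Gamma(3)$, then $(\zeta-1)/3$ is an algebraic integer all of whose conjugates have modulus less than $1$, so $\zeta=1$. In particular, $\Gamma(105)$ is torsion-free. By Kronecker's theorem, an element of $\Gamma(105)$ is unipotent if all its eigenvalues have modulus $1$.

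\subsection{Deformable actions}
We use the maximal Satake compactification of the space of inner products. For completeness, we verify the two properties we need.

\begin{lemma}\label{lem_satake}
There are an action of $GL_d(\ZZ)$ on a disk $\Theta$ and a continuous cocycle $c\colon GL_d(\ZZ)\times\Theta\to\RR^d$ such that the following holds whenever $gx=x$. The coordinates of $c(g,x)$ are logarithms of algebraic numbers. If $c(g,x)=0$, then all eigenvalues of $g$ have modulus $1$.
\end{lemma}
\begin{proof}
Send a positive definite symmetric matrix $q$ to $(\Lambda^kq/\|\Lambda^kq\|)_{1\leq k\leq d}$, using operator norms. Let $\Theta$ be the closure of the image. For $x=(q_k)_k\in\Theta$, define $c_k(g,x)$ and $gx$ by
\[
(\Lambda^kg)\,q_k\,(\Lambda^kg)^T=e^{c_k(g,x)}(gx)_k,\qquad\|(gx)_k\|=1.
\]
This defines an action and a cocycle. If $gx=x$, then $e^{c_k(g,x)}$ is an eigenvalue of an integral linear map.

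Let $q$ have eigenvalues $\lambda_1\geq\dots\geq\lambda_d$ and an orthonormal eigenbasis $u=(u_1,\dots,u_d)$. Put $t_j=\lambda_{j+1}/\lambda_j$ and $E_j=\langle u_1,\dots,u_j\rangle$. For $|I|=k$, the eigenvalue of $q_k$ on $\bigwedge_{i\in I}u_i$ is
\begin{equation}\label{eq_monomial}
\prod_jt_j^{\min(j,k)-|I\cap[1,j]|}.
\end{equation}
This formula defines a surjection $O(d)\times[0,1]^{d-1}\to\Theta$. The two largest eigenvalues of $q_k$ are $1$ and $t_k$ for $k<d$. So the image of $(u,t)$ determines $t$ and the subspaces $E_j$ with $t_j<1$. By \eqref{eq_monomial}, it is also determined by these data. The map $(u,t)\mapsto\sum_j(1-t_j)\mathrm{pr}_{E_j}$ to the space of symmetric matrices modulo scalars has the same fibers. Its image consists of the classes whose consecutive eigenvalues differ by at most $1$. This set is radially homeomorphic to a disk, so $\Theta$ is a disk.

Suppose $gx=x$ and $c(g,x)=0$. Let $k<k'$ be consecutive elements of $\{0,d\}\cup\{j\mid t_j=0\}$. By \eqref{eq_monomial}, $q_{k'}$ is the projection to $\Lambda^{k'}E_{k'}$. So $g$ preserves $E_{k'}$ and has determinant $\pm1$ on it, and the same holds for $E_k$. Moreover, $q_{k+1}$ is supported and positive definite on $\Lambda^kE_k\wedge E_{k'}\cong E_{k'}/E_k$. Hence $g$ preserves an inner product on $E_{k'}/E_k$.
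\end{proof}

\begin{proposition}\label{prop_deformable}
Every subgroup $G\leq\Gamma(105)$ has a deformable action whose isotropy groups consist of unipotent elements. If the unipotent elements of $G$ form a subgroup $G_u$, then $G$ has a free deformable action.
\end{proposition}
\begin{proof}
Choose a transcendental number $\eta>0$ such that $\eta\log a\notin\ZZ$ for every positive algebraic $a\neq1$. Let $G$ act on $\Theta\times(\RR/\ZZ)^d$ by
\[
\alpha_t(g)(x,y)=(gx,\;y+t\eta\,c(g,x)).
\]
The disk $\Theta\times\{0\}$ is invariant under $\alpha_0$. If $\alpha_1(g)$ fixes $(x,y)$, then $c(g,x)=0$, so $g$ is unipotent.

Now suppose that $G_u$ is a subgroup. It is normal in $G$. Define $E_0=0$ and $E_{i+1}/E_i=(\QQ^d/E_i)^{G_u}$. This flag is $G$-invariant, and it reaches $\QQ^d$ by Kolchin's theorem. In an adapted basis of $\ZZ^d$, the group $G$ is block upper triangular, and $G_u$ lies in the group $N$ of block upper triangular matrices with identity blocks on the diagonal. Multiplying the $(i,j)$-block by $s^{j-i}$ defines an endomorphism $\delta_s$ of the real block triangular group. Let $G$ act on the closed manifold $N(\RR)/N(\ZZ)$ by
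\[
\beta_t(g)\big(xN(\ZZ)\big)=\delta_{t\eta}(g)\,x\,\delta_0(g)^{-1}N(\ZZ).
\]
The action $\beta_0$ fixes the trivial coset. Let $1\neq g\in G_u$, and let the $j$-th block superdiagonal be the first non-zero one of $g-1$. For every $x\in N(\RR)$, the $j$-th block superdiagonal of $x^{-1}\delta_\eta(g)x$ is $\eta^j$ times that of $g$, and so it is not integral. Hence $\beta_1(g)$ has no fixed point. The product $\alpha_1\times\beta_1$ is free and deformable.
\end{proof}

\subsection{Congruence quotients}
We use two facts about a solvable subgroup $H\leq GL_d(\ZZ)$, see \cite[Chapters 2 and 4]{Seg}. It is polycyclic, by a theorem of Mal'cev. It also has the \emph{congruence subgroup property}: each finite index subgroup of $H$ contains some $H\cap\Gamma(n)$. The second fact rests on \cite{Che}.

Call $n$ \emph{admissible} if it has at most six distinct prime factors.

\begin{lemma}\label{lem_rank}
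For fixed $d$ and admissible $n$, the groups $GL_d(\ZZ/n)$ have bounded rank.
\end{lemma}
\begin{proof}
Rank is subadditive in extensions, so we may assume $n=p^e$. For $e\geq2$, the kernel of reduction modulo $p^2$ is a powerful $p$-group with at most $d^2$ generators. So it has rank at most $d^2$ \cite[Theorems 2.9 and 5.2]{DDMS}. The kernel of $GL_d(\ZZ/p^2)\to GL_d(\FF_p)$ and the $p$-subgroups of $GL_d(\FF_p)$ have order at most $p^{d^2}$. For $\ell\neq p$, an $\ell$-subgroup of $GL_d(\FF_p)$ is monomial over $\overline{\FF}_p$. So it is an extension of a subgroup of the symmetric group $S_d$ by an abelian group of rank at most $d$.
\end{proof}

\begin{lemma}\label{lem_cyclic}
Let $H\leq\Gamma(105)$. If the image of $H$ in $GL_d(\ZZ/n)$ is a Dress group for every admissible $n$, then $H$ is cyclic.
\end{lemma}
\begin{proof}
The image of $H$ modulo $105^e$ is the product of its images modulo $3^e$, $5^e$ and $7^e$, and these are its Sylow subgroups. So one of them is cyclic. Some prime occurs for infinitely many $e$. Hence $H$ is abelian, and therefore free abelian of finite rank.

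Suppose that this rank is at least $2$. Choose $n$ with $H\cap\Gamma(n)\subset H^{30}$. For $\ell\in\{2,3,5\}$, the Sylow $\ell$-subgroup $P$ of the image of $H$ modulo $n$ is not cyclic. Consider the kernels in $P$ of the reductions modulo the maximal prime powers dividing $n$. Their intersection is trivial. If $P/(K\cap K')$ were cyclic for any two of them, then they would be totally ordered by inclusion. One of them would then be trivial, and $P$ would be cyclic. So at most two prime powers suffice to make the Sylow $\ell$-subgroup of the image non-cyclic. Combining the three values of $\ell$, we find an admissible divisor of $n$ modulo which $H$ has non-cyclic Sylow subgroups for three primes. This is a contradiction.
\end{proof}

\section{Finitely amenable actions}\label{sec_amenable}

For a $G$-set $\Omega$, let $\Delta^N(\Omega)\subset\ell^1(\Omega)$ be the space of probability measures supported on at most $N+1$ points. Let $\cF$ be a family of subgroups of $G$.

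\begin{definition}
A compact $G$-space $X$ is \emph{$N$-$\cF$-amenable} if the following holds for every finite $S\subset G$ and $\epsilon>0$. There are a $G$-set $\Omega$ with stabilizers in $\cF$ and a continuous map $f\colon X\to\Delta^N(\Omega)$ such that $\|f(sx)-sf(x)\|_1\leq\epsilon$ for all $s\in S$, $x\in X$. It is \emph{finitely $\cF$-amenable} if this holds for some $N$.
\end{definition}

For $\cF=\VC$, this is equivalent to the definition in \cite[Section 2]{Bar2}. By compactness, we may truncate and normalize $f$ so that it involves only finitely many points of $\Omega$. The property passes to subgroups and pulls back along $G$-maps. Almost equivariant maps to $\Delta^N(\Omega)$ and $\Delta^{N'}(\Omega')$ on two spaces give such a map to $\Delta^{N+N'+1}(\Omega\sqcup\Omega')$ on their join. We also need a transitivity principle, compare \cite{BB}.

\begin{lemma}\label{lem_transitivity}
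Suppose that $X$ is $N$-$\cF$-amenable as a $G$-space, and $N'$-$\VC$-amenable as an $H$-space for every $H\in\cF$. Then the $G$-space $X$ is $((N+1)(N'+1)-1)$-$\VC$-amenable.
\end{lemma}
\begin{proof}
Given $S$ and $\epsilon$, choose $f=(f_w)_{w\in\Omega}$ with $f_w=0$ for all but finitely many $w$. Write each $w$ as $\gamma_wv$, where $v$ lies in a fixed set of orbit representatives. For each $v$, choose a $G_v$-set $\Omega_v$ with virtually cyclic stabilizers and a map $h_v\colon X\to\Delta^{N'}(\Omega_v)$. We can require it to be equivariant up to $\epsilon$ for the finitely many elements $\gamma_{sw}^{-1}s\gamma_w\in G_v$ with $s\in S$, $w\in Gv$ and $f_w\neq0$. Then
\[
F(x)=\sum_{w=\gamma_wv}f_w(x)\,\gamma_wh_v(\gamma_w^{-1}x)
\]
is a probability measure on $\coprod_vG\times_{G_v}\Omega_v$ supported on at most $(N+1)(N'+1)$ points. The triangle inequality gives $\|F(sx)-sF(x)\|_1\leq2\epsilon$.
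\end{proof}

We quote two results.
\begin{enumerate}
\item[(d)] A free action of a finitely generated nilpotent group on a finite-dimensional compact metrizable space is finitely $\{1\}$-amenable \cite[Theorem 1.1 and Corollary 1.10]{Bar1}, see also \cite{SWZ}.
\item[(e)] Let $Q$ act properly and cocompactly on a manifold, commuting with a flow. For every $\alpha$ there is an invariant open cover with virtually cyclic stabilizers such that each flow segment of length $2\alpha$ lies in one of its members. Its multiplicity is bounded in terms of the dimension of the manifold \cite[Theorem 1.1]{KR}.
\end{enumerate}

The next lemma verifies the Dress--Farrell--Hsiang condition of \cite{UW} in two cases. The contracting maps are those of \cite{BFL,Win}. We include the proof because we need a uniform bound on the dimension.

\begin{lemma}\label{lem_contract}
Let $Q=\ZZ^2$, or let $Q=\ZZ^n\rtimes_A\ZZ$, where $n\geq1$, no eigenvalue of $A$ is a root of unity, and $A$ is unipotent modulo $3$, $5$ and $7$. Let $S$ be the standard symmetric generating set. There is an $N$, depending only on the Hirsch length of $Q$, such that for every $\epsilon>0$ there is a finite quotient of $Q$ with the following property.

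For every preimage $L\leq Q$ of a Dress subgroup, there are an $L$-set $\Omega$ whose stabilizers have infinite index in $Q$ and an $L$-map $\phi\colon Q\to\Delta^N(\Omega)$ such that $\|\phi(qs)-\phi(q)\|_1\leq\epsilon$ for $q\in Q$, $s\in S$.
\end{lemma}
\begin{proof}
The quotient will be a product of three $\ell$-group quotients $Q_\ell$, $\ell\in\{3,5,7\}$. A Dress subgroup has cyclic image in one of them. So it suffices to treat the preimage $L$ of a cyclic subgroup of $Q_\ell$. Let $a$ be a large power of $\ell$. We regard $\RR$ as a subcomplex of $\Delta^1(\ZZ)$.

For $Q=\ZZ^2$, take $Q_\ell=(\ZZ/a)^2$, so that $L=\ZZ v+a\ZZ^2$. By the pigeonhole principle, there is a non-zero homomorphism $\lambda\colon\ZZ^2\to\ZZ$ with coefficients of absolute value at most $\sqrt a$ and $\lambda(v)\in a\ZZ$. Then $\phi=\lambda/a\colon Q\to\RR$ is as required once $2/\sqrt a\leq\epsilon$.

In the second case, $Q$ acts freely, properly and cocompactly on $\RR^n\times\RR$ by $(v,j)(x,t)=(v+A^jx,j+t)$. This action commutes with the flow in the $t$-direction. Take a cover as in (e). Shrink each member $U$ to the set of midpoints of flow segments of length $2\alpha$ in $U$. Choose an equivariant partition of unity subordinate to the shrunken cover, and average it along the flow over $[-\alpha,\alpha]$. For $\alpha\geq1/\epsilon$, we get a continuous $Q$-map $\psi\colon\RR^n\times\RR\to\Delta^N(\Omega)$, where $\Omega$ has virtually cyclic stabilizers, such that
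\[
\|\psi(x,t+1)-\psi(x,t)\|_1\leq\epsilon.
\]
By equivariance and cocompactness, there is a $\delta>0$ such that
\[
\|\psi(x+A^ty,t)-\psi(x,t)\|_1\leq\epsilon\qquad\text{for }t\in\ZZ,\ |y|\leq\delta.
\]

Choose $a\geq\max(1/\delta,2/\epsilon)$. The order $o$ of $A$ modulo $a$ is a power of $\ell$. Put $b=a^2o$ and $Q_\ell=(\ZZ/a)^n\rtimes\ZZ/b$. Every cyclic subgroup of $Q_\ell$ is generated by the image of some $g=(v,j)$, where $j$ is a positive divisor of $b$. If $j\geq a$, then $L\leq\ZZ^n\rtimes j\ZZ$, and we take $\phi(w,t)=t/j\in\RR$.

Suppose $j<a$. Then $ao$ divides $b/j$, so $g^{b/j}\in a\ZZ^n\times\{b\}$. Hence $L$ is generated by $a\ZZ^n$ and $g$. Since $1-A^j$ is invertible over $\RR$, there is a point $p$ with $v+A^jp=p$. Put $\theta(x,t)=((x-p)/a,t)$. Conjugation by $\theta$ sends $(au,0)$ to $(u,0)$ and $g$ to $(0,j)$. So it defines an injective homomorphism $L\to Q$, through which we let $L$ act on $\Omega$. Let $\phi$ be the restriction of $\psi\theta$ to $Q\subset\RR^n\times\RR$. Right multiplication by a generator changes $\theta(w,t)$ by $(0,\pm1)$ or by $(\pm A^te_i/a,0)$. So $\phi$ is as required.
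\end{proof}

\begin{proposition}\label{prop_ends}
Let $G\leq\Gamma(105)$ be triangularizable over $\mathbb C$. Let $\Phi_k$ be its image in $GL_d(\ZZ/(k+1))$, and let $I_k$ be a non-empty finite $\Phi_k$-set whose stabilizers are Dress groups. Then $C=\prod_{k\geq0}I_k$ is finitely $\VC$-amenable.
\end{proposition}
\begin{proof}
We show by induction on $h$ that there is an $N_h$ such that $C$ is $N_h$-$\VC$-amenable for every $H\leq G$ of Hirsch length at most $h$. For $h\leq1$ we can take $N_h=0$.

Let $H$ have Hirsch length $h\geq2$. We claim that $H$ maps onto a group $Q$ as in Lemma~\ref{lem_contract}. The unipotent elements of $H$ form the kernel $H_u$ of the diagonal homomorphism. The quotient $H/H_u$ is free abelian by the remarks at the beginning of Section~\ref{sec_linear}. If it has rank at least $2$, then $H$ maps onto $\ZZ^2$. The same is true if it has rank $0$, since $H$ is then torsion-free, nilpotent and not cyclic.

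Otherwise $H=H_u\rtimes\langle g\rangle$. It maps onto $\ZZ^n\rtimes_A\ZZ$, where $\ZZ^n\neq0$ is the abelianization of $H_u$ modulo torsion. Here $\QQ^n$ is a quotient of the Lie algebra of $H_u$. So the characteristic polynomial of $A$ divides that of conjugation by $g$ on $M_d(\ZZ)$, and this conjugation is trivial modulo $105$. Thus $A$ is unipotent modulo $3$, $5$ and $7$, and $1$ is the only root of unity which can be an eigenvalue of $A$. If $1$ is an eigenvalue, then $H$ maps onto $\ZZ^2$. This proves the claim.

Given $\epsilon$, choose a finite quotient of $Q$ as in Lemma~\ref{lem_contract}. By the congruence subgroup property, the map from $H$ to this quotient factors through the image of $H$ in some $\Phi_k$. So each $H$-orbit in $I_k$ maps equivariantly to some $Q/L$, where $L$ is the preimage of a Dress group. The map
\[
Q/L\to\Delta^N(Q\times_L\Omega),\qquad qL\mapsto q\,\phi(q^{-1})
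\]
is well defined, and it is equivariant up to $\epsilon$ for the generators of $Q$. As $\epsilon$ is arbitrary, the $H$-space $C$ is $N$-amenable for the family of subgroups of infinite index, with $N$ bounded in terms of $h$. These subgroups have smaller Hirsch length, so Lemma~\ref{lem_transitivity} completes the induction.
\end{proof}

\section{Applications}\label{sec_applications}

Every subgroup of $\Gamma(105)$ acts freely and properly on the contractible manifold of inner products on $\RR^d$. So Theorem~\ref{thm_disk} applies to it.

\begin{lemma}\label{lem_finiteindex}
Let $G_0\leq G$ have finite index. If $G_0$ acts on a disk $D$, then $G$ acts on a disk $D'$ such that each isotropy group has a finite index subgroup which lies in $G_0$ and fixes a point of $D$. If $D$ is finitely $\VC$-amenable, then so is $D'$.
\end{lemma}
\begin{proof}
We may assume that $G_0$ is normal. The coinduced space $D'=\mathrm{map}_{G_0}(G,D)$ is a finite product of disks. Evaluation at $1$ is a $G_0$-map $D'\to D$. For the last claim, apply Lemma~\ref{lem_transitivity} to the family of subgroups of $G_0$, using the constant map from $D'$ to the uniform measure on $G/G_0$.
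\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_linear}]
By Lemma~\ref{lem_finiteindex}, we may assume that $G\leq\Gamma(105)$ and that its unipotent elements form a subgroup. Proposition~\ref{prop_deformable} provides a free deformable action. Let $\pi_k$ run through the reductions modulo admissible integers. By Lemma~\ref{lem_rank}, Theorem~\ref{thm_main} applies. By Lemma~\ref{lem_cyclic}, it yields a Euclidean retract with cyclic isotropy. Now use Theorem~\ref{thm_disk}.

Arithmetic subgroups of $\QQ$-anisotropic semisimple groups have no non-trivial unipotent elements, so they satisfy the hypothesis. For right-angled Artin groups, we use a Galois conjugation argument due to Agol. Such a group embeds into a right-angled Coxeter group \cite{DJ}, say with generators $s_1,\dots,s_n$. Define a symmetric form by $b_t(e_i,e_i)=1$ and, for $i\neq j$, by $b_t(e_i,e_j)=0$ if $s_i$ and $s_j$ commute and $b_t(e_i,e_j)=-t$ otherwise. The representation $s_i(x)=x-2b_t(e_i,x)e_i$ is faithful for real $t\geq1$ \cite{Vin}. Let $t$ be a power of $1+\sqrt2$ whose Galois conjugate $t'$ satisfies $|t'|<1/n$. Then $b_{t'}$ is positive definite. So the image in $GL_n(\ZZ[\sqrt2])\leq GL_{2n}(\ZZ)$ has no non-trivial unipotent elements.
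\end{proof}

In particular, Theorem~\ref{thm_linear} covers all finitely generated Coxeter groups \cite{HW}. Using the first assertion of Proposition~\ref{prop_deformable} in the same proof, we obtain the following.

\begin{corollary}
The group $GL_d(\ZZ)$ acts on a closed disk such that every isotropy group is virtually cyclic or virtually unipotent. \qed
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm_polyz}]
By the Auslander--Swan and Lie--Kolchin theorems, a finite index subgroup of $G$ is isomorphic to a subgroup of some $GL_d(\ZZ)$ which is triangularizable over $\mathbb C$, see \cite[Chapters 2 and 5]{Seg}. By Lemma~\ref{lem_finiteindex}, we may assume that $G$ is a triangularizable subgroup of $\Gamma(105)$. Then $G_u$ is a finitely generated nilpotent group, and $G/G_u$ is free abelian of finite rank.

Let $M$ be the product of the free deformable action from Proposition~\ref{prop_deformable} with a free action of $G/G_u$ on the circle by rotations. Scaling the angles shows that $M$ is deformable. Applying (d) to the circle, we see that $M$ is finitely amenable for the family of subgroups of $G_u$. Applying (d) to $G_u$ and using Lemma~\ref{lem_transitivity}, we see that $M$ is finitely $\VC$-amenable.

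Let $\Phi_k$ be as in Proposition~\ref{prop_ends}. The rank of $\Phi_k$ is at most the length of a polycyclic series of $G$. So Theorem~\ref{thm_main} yields a Euclidean retract $X$ with $G$-maps $X\to M^{*m}*V_k$, where $V_k=I_0\times\dots\times I_{k-1}$. Its isotropy groups are cyclic by Lemma~\ref{lem_cyclic}.

Choose $N$ such that $M^{*m}$ and $C=\prod_kI_k$ are $N$-$\VC$-amenable, using Proposition~\ref{prop_ends}. Given a finite set $S\subset G$ and $\epsilon>0$, choose maps $M^{*m}\to\Delta^N(\Omega)$ and $f\colon C\to\Delta^N(\Omega')$ as in the definition. For large $k$, the map $f$ varies by at most $\epsilon$ on the fibers of $C\to V_k$. Composing $f$ with any section gives a map on $V_k$ which is equivariant up to $3\epsilon$ for $S$. The same is then true for the composite
\[
X\to M^{*m}*V_k\to\Delta^{2N+1}(\Omega\sqcup\Omega').
\]
Hence $X$ is finitely $\VC$-amenable. Theorem~\ref{thm_disk} provides a disk with a $G$-map to $X$, and this disk inherits both properties.
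\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_periodic}]
By Theorem~\ref{thm_polyz}, $\ZZ^2$ acts on a disk with cyclic isotropy. Taking products with cubes and passing to boundaries gives such actions on all disks and spheres of large dimension. A common periodic point of the two generators would have an isotropy group of finite index in $\ZZ^2$.
\end{proof}

\end{document}
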